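\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Cp}{\mathbb C_+}
\newcommand{\Cb}{\overline{\mathbb C}_+}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Singular Spectrum for Shear Flows]
{Singular Continuous Spectrum and Subexponential Growth for Plane Shear Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the two-dimensional Euler equation, linearized at a monotone
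convex shear flow, can have singular continuous spectrum, and that linear
inviscid damping can fail on the continuous subspace. The second derivative
of the profile can be arbitrarily close to Lipschitz, and this is sharp. We
also construct a smooth monotone shear flow without unstable modes for which
a smooth perturbation grows like $e^{c\sqrt t}$. Up to the value of $c$, no
shear flow without unstable modes allows faster growth.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $(b(y),0)$ be a shear flow of an ideal incompressible fluid in the channel
$\T\times I$, where $\T=\R/2\pi\mathbb Z$ and $I=[-1,1]$. The vorticity
$\omega$ of a small perturbation obeys
\begin{equation}\label{euler}
\partial_t\omega+b\,\partial_x\omega-b''\partial_x\psi=0,\qquad
\Delta\psi=\omega,\qquad \psi|_{y=\pm1}=0,
\end{equation}
and its velocity is $u=(-\partial_y\psi,\partial_x\psi)$. The mean of $\omega$
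in $x$ does not change with time, and we take it to be zero. The $k$th Fourier
coefficient evolves by the group $e^{-iktL_k}$, where
\[ L_k=b+b''G_k \]
is the Rayleigh operator and $G_k$ is the inverse of $k^2-\partial_y^2$ with
Dirichlet conditions. The flow is called spectrally stable if none of the
$L_k$ has a non-real eigenvalue. The classical theory, beginning with
Rayleigh's inflection point criterion, is mostly concerned with deciding when
this is so (see \cite{DR}). One would also like to know what spectral
stability says about the solutions of \eqref{euler}.

The usual picture goes back to Case \cite{Case} and Dikii \cite{Dik}. A
perturbation should consist of normal modes, possibly multiplied by powers of
$t$, and of a remainder whose velocity tends to zero. The decay of the
remainder is known as inviscid damping. Rigorous results for monotone profiles
were obtained by Rosencrans and Sattinger \cite{RS}, Faddeev \cite{Fad},
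Stepin \cite{St} and Zillinger \cite{Zil}. Wei, Zhang and Zhao \cite{WZZ}
proved damping at the optimal rate for monotone $C^4$ profiles without
embedded eigenvalues, and absence of eigenvalues is also assumed in the
nonlinear theory \cite{IJ,MZ}. Ren and Zhang \cite{RZ} studied flows with an
embedded eigenvalue and found linear growth when it is multiple. These works
leave open whether the picture is correct for monotone flows when nothing is
assumed about the real spectrum. There are two ways in which it might fail.

The first is the presence of singular continuous spectrum. The question is
cleanest for convex profiles, where \eqref{euler} conserves
$\int|\omega|^2/b''$. Let $\cX$ be the Hilbert space of vorticities which
vanish where $b''=0$ and for which this integral is finite. On $\cX$ the
solution is $e^{-it\cH}\omega_0$ with $\cH$ self-adjoint. Lin and Xu \cite{LX}
applied the RAGE theorem in spaces of this kind, and obtained damping on the
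continuous subspace in the sense of time averages. On the absolutely continuous
subspace the averaging is unnecessary. So one has to decide whether these two
subspaces can differ.

The second is growth faster than any power of $t$. Polynomial bounds hold when
there is a suitable conserved quadratic form with finitely many negative
directions \cite{LZ2}. For a general smooth profile no such form is available,
and the spectral radius formula only gives $O(e^{\eta t})$ for each Fourier
mode and each $\eta>0$. As far as we know, neither superpolynomial growth for
a spectrally stable shear flow nor singular continuous spectrum for a profile
with $b'>0$ has been exhibited before.

We prove that both occur, and in each case we find the limit of what is
possible. Let $P_{\rm sc}$ be the projection onto the singular continuous
subspace of $\cH$.

\begin{theorem}\label{main}
{\rm (a)} Let $h:(0,\infty)\to[1,\infty)$ be nondecreasing and unbounded.
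There is a convex profile $b\in C^2(I)$ with $b'>0$ and
\begin{equation}\label{modulus}
|b''(y)-b''(y')|\le C|y-y'|\,h(|y-y'|^{-1}),
\end{equation}
for which $\cH$ has no eigenvalues and $P_{\rm sc}\ne0$. Moreover, there are
times $T_n\to\infty$ such that, for every $\omega_0\in\cX$, the velocity
$u(T_n)$ converges in $L^2$ to the velocity field of $P_{\rm sc}\omega_0$.

{\rm (b)} If $b$ is convex, $b'>0$ and $b''$ is Lipschitz, then
$P_{\rm sc}=0$.
\end{theorem}

In the example of part (a), damping thus fails for an open dense set of data
in $\cX$. This set contains smooth functions.

\begin{theorem}\label{growth}
{\rm (a)} There are a spectrally stable profile $b\in C^\infty(I)$ with
$b'>0$, a smooth initial vorticity and a constant $c>0$ such that
\[ \|u(t)\|_{L^2}\ge e^{c\sqrt t}\qquad\text{for all large }t. \]

{\rm (b)} For every spectrally stable profile $b\in C^2(I)$, monotone or not,
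and all $t\ge0$,
\[ \|\omega(t)\|_{L^2}\le\sqrt2\,
\exp\Big(2\sqrt{\|b''\|_\infty\,t}\Big)\|\omega_0\|_{L^2}. \]
\end{theorem}

Both examples can be taken arbitrarily close in $H^2(I)$ to the Couette
profile $b(y)=y$.

The closest earlier results concern other operators. Faddeev \cite{Fad}
observed that $L_k$ is an instance of the Friedrichs model. For that model
Pavlov and Petras \cite{PP} showed that singular continuous spectrum can appear
when the H\"older exponent of the kernel is below $1/2$. Our kernel contains
$\sqrt{b''}$, so this agrees with the threshold in Theorem~\ref{main}.
Pavlov \cite{Pav} showed that spectral singularities of infinite order give
non-self-adjoint Schr\"odinger operators a complicated spectral structure.
In these examples the perturbation is chosen independently of the free
operator. In $L_k$, both are determined by the single function $b$.

Here is the plan of the proof. The eigenvalues of $L_k$ are the zeros of a
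dispersion function $D_k$. When the velocity is used as the independent
variable, the imaginary part of $D_k$ on the real axis equals $-(b^{-1})''$
times a positive factor which involves only $(b^{-1})'$. A fixed point argument
therefore lets us prescribe $D_1$ exactly, and by placing the curvature of $b$
in a thin layer we keep the other $D_k$ free of zeros. An approximation would
not do, since a small error in $D_1$ can destroy singular spectrum or create
unstable modes. For Theorem~\ref{main} we build $D_1$ by repeatedly dividing
each real zero into two, each carrying about half of the spectral weight. For
Theorem~\ref{growth} we give $D_1$ a singular inner factor.

\section{A Dispersion Lemma}\label{disp}

Throughout, $\Cp$ is the open upper half-plane and
\[ \cC g(z)=\int_\R\frac{g(c)}{c-z}\,dc, \]
with the same notation for measures. We use three standard facts.
\begin{itemize}
\item[(C1)] If $g\in C^\gamma(\R)$, $0<\gamma<1$, is supported in $[-M,M]$,
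then $\cC g$ extends continuously to $\Cb$, $\Im\cC g=\pi g$ on $\R$ for
real $g$, and $\sup|\cC g|\le C(M,\gamma)\|g\|_{C^\gamma}$.
\item[(C2)] If $F$ is bounded and analytic in $\Cp$, tends to $\lambda\in\R$
at infinity, and $\Im F$ has compactly supported boundary values $\pi g$, then
$F=\lambda+\cC g$.
\item[(C3)] A finite positive measure satisfies
$\sigma(\{c\})=\lim_{\eta\downarrow0}\eta\,|\cC\sigma(c+i\eta)|$.
\end{itemize}

Call $b$ \emph{admissible} if $b'>0$ on $I$ and $b''$ is H\"older continuous.
Since $L_{-k}=L_k$, we take $k\ge1$. For $z\in\Cp$ put
\[ q_z=\frac{b''}{b-z},\qquad
T_z=-\partial_y^2+k^2+q_z:\ H^1_0(I)\to H^{-1}(I). \]
If $\phi=G_k\omega$, then
\begin{equation}\label{res}
(L_k-z)\omega=f\quad\Longleftrightarrow\quad T_z\phi=\frac f{b-z}.
\end{equation}
Let $\phi_\pm(y,z)$ solve the Rayleigh equation $\phi''=(k^2+q_z)\phi$ with
$\phi_\pm(\pm1)=0$ and $\phi_\pm'(\pm1)=\mp1$. Their Wronskian is constant, so
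$\phi_-(1)=\phi_+(-1)$. The dispersion function is
\[ D_k(z)=\frac k{\sinh2k}\,\phi_-(1,z). \]
It is analytic in $\Cp$ and tends to $1$ at infinity. Since $L_k$ is real, the
flow is spectrally stable exactly when no $D_k$ vanishes in $\Cp$. Integration
by parts shows that, for $z\in\Cp$,
\begin{equation}\label{wall}
T_z\phi=j\in L^2\quad\Longrightarrow\quad
\phi'(-1)\,\phi_-(1,z)=\int_I\phi_+j\,dy.
\end{equation}

We first pass to real $z$.

\begin{lemma}\label{limit}
Let $b$ be admissible and let $f$ be H\"older continuous. Then
$f/(b-z)\in H^{-1}$, $\phi_\pm(\cdot,z)\in C(I)$ and $T_z$ extend to $\Cb$
continuously in norm. For $z\in\Cb$, the operator $T_z$ is invertible if and
only if $D_k(z)\ne0$.
\end{lemma}

\begin{proof}
Choose a H\"older function $m$ on $\R$ with $m\circ b=f/b'$, and write
$c=\Re z$. A primitive of $f/(b-z)$ is
\begin{equation}\label{prim}
Q_z(y)=\int_{b(-1)}^{b(y)}\frac{m(v)-m(c)}{v-z}\,dv+m(c)\log(b(y)-z).
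\end{equation}
The integrand is $O(|v-c|^{\gamma-1})$ for some $\gamma>0$. Hence $Q_z$
extends to a continuous map from $\Cb$ to $L^2(I)$, which proves the first
assertion.

Now take $f=b''$. The pairing of $q_z\phi$ with $\psi\in H^1_0$ is
$-\int Q_z(\phi\psi)'$, so $T_z$ extends continuously. Being a norm limit of
compact perturbations of $k^2-\partial_y^2$, the extension is invertible
whenever it is injective. In terms of $\chi=\phi'-Q_z\phi$ the Rayleigh
equation reads
\begin{equation}\label{system}
\phi'=Q_z\phi+\chi,\qquad \chi'=(k^2-Q_z^2)\phi-Q_z\chi,
\end{equation}
and $\phi_\pm$ have the data $(\phi,\chi)(\pm1)=(0,\mp1)$. The coefficients
depend continuously on $z\in\Cb$ in $L^1$, so $\phi_\pm$ extend continuously.
The kernel of $T_z$ consists of the solutions of \eqref{system} with
$\phi(-1)=\phi(1)=0$, and it is nontrivial exactly when $\phi_-(1,z)=0$.
\end{proof}

Let $v_\pm=b(\pm1)$ and $p=(b^{-1})'$. For $c\in[v_-,v_+]$ and $0\le s\le1$ set
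\[ J_\pm(s)=(v_\pm-c)\,p\big(c+s(v_\pm-c)\big), \]
and let $\varphi_\pm(s;c)$ solve the Volterra equation
\begin{equation}\label{volterra}
\varphi_\pm(s)=1+k^2\int_0^s\!\!\int_0^{s_1}\frac{s_2^2}{s_1^2}
J_\pm(s_1)J_\pm(s_2)\varphi_\pm(s_2)\,ds_2\,ds_1 .
\end{equation}
Define
\begin{equation}\label{adef}
a_k(c)=\frac k{\sinh2k}(c-v_-)(v_+-c)\,\varphi_-(1;c)\,\varphi_+(1;c).
\end{equation}
These formulas make sense for any positive continuous $p$. The kernel in
\eqref{volterra} is bounded and nonnegative. Therefore $\varphi_\pm\ge1$, and
$a_k$ depends continuously on $p$ and $v_\pm$ in the uniform norm. Differentiating
\eqref{volterra} in $c$, we also see that $p\in C^j$ implies $a_k\in C^j$, with
a bound depending only on $k$, $j$ and bounds for $|v_\pm|$ and $\|p\|_{C^j}$.

The next lemma rests on the solution of the Rayleigh equation which is regular
at the critical layer. Formulas of this type appear in \cite{RS,WZZ}.

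\begin{lemma}[Dispersion Lemma]\label{displemma}
If $b$ is admissible, then $D_k=1+\cC g_k$, where $g_k=-a_kp'$ on $[v_-,v_+]$
and $g_k=0$ elsewhere.
\end{lemma}

\begin{proof}
The function $D_k$ is continuous and bounded on $\Cb$, and it is real on
$\R\setminus[v_-,v_+]$. By (C2) it suffices to compute $\Im D_k(c)$ at
$c=b(y_c)$, $|y_c|<1$. For $z\in\Cp$, integration of the derivative of
$\phi_-'\overline{\phi_+}-\phi_-\overline{\phi_+'}$ gives
\[ \Im\phi_-(1,z)=\int_I(\Im q_z)\,\phi_-\overline{\phi_+}\,dy. \]
Let $z=c+i\eta$ and $\eta\downarrow0$. By Lemma~\ref{limit},
\begin{equation}\label{imphi}
\Im\phi_-(1,c)=\pi\frac{b''(y_c)}{b'(y_c)}\,
\phi_-(y_c,c)\,\overline{\phi_+(y_c,c)}.
\end{equation}
On either side of $y_c$, regard $\varphi_\pm$ as a function of $y$ through
$b(y)=c+s(v_\pm-c)$. Then \eqref{volterra} gives
$((b-c)^2\varphi_\pm')'=k^2(b-c)^2\varphi_\pm$. So
$\Phi_\pm=(b-c)\varphi_\pm$ solves the Rayleigh equation, with
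$\Phi_\pm(y_c)=0$ and $\Phi_\pm'(y_c)=b'(y_c)$. By \eqref{prim} and
\eqref{system}, $\phi_\pm'$ grows at most logarithmically at $y_c$. Evaluating
the Wronskian of $\Phi_\pm$ and $\phi_\pm$ at $y_c$ and at $\pm1$, we find
\[ b'(y_c)\,\phi_\pm(y_c,c)=|v_\pm-c|\,\varphi_\pm(1;c). \]
It remains to insert this in \eqref{imphi} and to note that
$p'(c)=-b''(y_c)/b'(y_c)^3$.
\end{proof}

\section{A Realization Lemma}\label{real}

We now solve the inverse problem. The profile will be affine on both sides of
a thin layer. Modifications of Couette flow on this scale were used by Lin and
Zeng \cite{LZ1} to produce neutral and unstable modes.

\begin{lemma}[Realization Lemma]\label{realize}
Let $g$ be real, H\"older continuous and compactly supported. Suppose that
$F=1+\cC g$ satisfies $\Re F\ge-1/4$ in $\Cp$. For every small $\eps>0$ there
is an admissible profile $b$, with $b(0)=0$ and
$\|b-y\|_{H^2}=O(\sqrt\eps)$, which has the following properties.
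\begin{enumerate}
\item $D_1(z)=F(z/\eps)$.
\item For $k\ge2$, $D_k$ has no zeros in $\Cb$.
\item $b''(y)=\rho(y)\,g(b(y)/\eps)$ with $\rho\in C^1$ positive, and $b''$ is
supported in $|y|\le C\eps$. If $g$ is smooth, so is $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in C^\gamma$ be supported in $[-M,M]$, and let $\eps M<1/3$. Constants
in this proof do not depend on $\eps$.

1. Consider the closed convex set of functions $p\in C[-2,2]$ with
$|p-1|\le1/2$. For such $p$, define $v_\pm$ by $\int_0^{v_\pm}p=\pm1$, so that
$2/3\le|v_\pm|\le2$, and define $a_k=a_k[p]$ by \eqref{adef}. For $|c|\le1/3$
we have $a_1(c)\ge(9\sinh2)^{-1}$. The map which takes $p$ to the function
\[ v\mapsto1-\int_0^v\frac{g(c/\eps)}{a_1[p](c)}\,dc \]
is continuous. Its values differ from $1$ by $O(\eps)$ and have uniformly
bounded derivatives. For small $\eps$, Schauder's theorem gives a fixed point
$p$.

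Let $b$ be the inverse of $v\mapsto\int_0^vp$. Since $\|p\|_{C^1}\le C$, we
have $\|a_k\|_{C^1}\le C_k$. Also
\[ -a_1p'=g(\cdot/\eps),\qquad
b''=\frac{g(\cdot/\eps)}{a_1p^3}\circ b . \]
Thus $b$ is admissible, the $H^2$ bound holds, and (1) follows from
Lemma~\ref{displemma}. If $g$ is smooth, then $p\in C^j$ implies $a_1\in C^j$
and hence $p\in C^{j+1}$. This proves (3).

2. Next we treat large $k$. Define $m$ by $m\circ b=b''/b'$ and extend it by
zero. The function $m(\eps\,\cdot)$ is supported in $[-M,M]$ and bounded in
$C^\gamma$. For $z\in\Cp$, consider the primitive of $q_z$ given by
\[ Q(y)=\int_{-\infty}^{b(y)/\eps}\frac{m(\eps s)}{s-z/\eps}\,ds. \]
It satisfies $|Q(y)|\le C+C\log_+(\eps/|b(y)-\Re z|)$. This is clear when
$|z|\ge(M+1)\eps$. Otherwise, restrict the integral to $|s|\le M+2$ and
subtract $m(\Re z)$ as in \eqref{prim}. Hence $\|Q\|_{L^4}\le C$. For
$\phi\in H^1_0$ we have $\|\phi\|_4^4\le\|\phi\|_2^3\|\phi'\|_2$, and so
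\[ \Big|\int q_z|\phi|^2\Big|\le2\|Q\|_4\|\phi\|_4\|\phi'\|_2
\le Ck^{-3/4}\big(\|\phi'\|_2^2+k^2\|\phi\|_2^2\big). \]
By continuity the resulting bound holds for real $z$ too. So there is $k_0$,
independent of $\eps$, such that $T_z$ is injective for $k\ge k_0$ and all
$z\in\Cb$. This gives (2) for these $k$.

3. Let $2\le k<k_0$ and $r_k=a_k/a_1$. By Lemma~\ref{displemma},
\[ D_k(\eps z)=1+\cC\big[g\,r_k(\eps\,\cdot)\big](z). \]
For $p=1$ and $c=0$ the solution of \eqref{volterra} is $\sinh(ks)/(ks)$, so
that $a_k(0)=\tanh k/(2k)$. Since $p\to1$ uniformly and $\|a_k\|_{C^1}\le C_k$,
the function $r_k(\eps\,\cdot)$ converges in $C^1[-M,M]$, as $\eps\to0$, to the
constant
\[ \theta_k=\frac{\tanh k}{k\tanh1}<\frac23 . \]
By (C1), $D_k(\eps z)\to1-\theta_k+\theta_kF(z)$ uniformly on $\Cb$. The limit
has real part at least $1-\frac54\theta_k>\frac16$. This completes the proof
of (2).
\end{proof}

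Both of our examples are small perturbations of one function $F_0$. The Cauchy
transform of $\pi^{-1}\sqrt{(1-c^2)_+}$ is $\sqrt{z^2-1}-z$. It has modulus at
most $1$ and equals $-1$ at $z=1$. Let $\kappa_r$ be an even smooth probability
density which is positive exactly on $(-r,r)$, and put
\[ g^{(0)}=\frac9{8\pi}\,\kappa_r*\sqrt{(1-c^2)_+},\qquad F_0=1+\cC g^{(0)} . \]
Then $\Im F_0>0$ in $\Cp$ and on $(-1-r,1+r)$, and $F_0>1$ to the left of this
interval. On $[1+r,\infty)$ the function $F_0$ increases to $1$, and
$F_0(1+r)<0$ if $r$ is small. Fix such an $r$ and translate the only zero of
$F_0$ to the origin. We then have
\begin{equation}\label{seed}
\begin{gathered}
\Re F_0\ge-\tfrac18,\qquad \{z\in\Cb:F_0(z)=0\}=\{0\},\\
0\notin\supp g^{(0)},\qquad F_0'(0)>0 .
\end{gathered}
\end{equation}

\section{A Halving Lemma}\label{half}

Fix $h$ as in Theorem~\ref{main}. Decreasing it if necessary, we assume that
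$h(r)\le1+r^{1/4}$. For functions on $\Cb$ set
\[ \|F\|_h=\sup|F|+
\sup_{z\ne z'}\frac{|F(z)-F(z')|}{|z-z'|\,h(|z-z'|^{-1})}. \]
Any function with $\|F\|_h<\infty$ is H\"older continuous.

Let $\cF$ be the class of functions $F=\lambda+\cC g$, with $\lambda>0$ and
$0\le g\in C_c^\infty$, $g\not\equiv0$, whose zero set $Z(F)$ in $\Cb$ is finite
and disjoint from $\supp g$. Such an $F$ is Lipschitz on $\Cb$ and has positive
imaginary part in $\Cp$. Its zeros are real, and near each of them $F$ is
analytic, with $F'>0$ on the real axis. By the Herglotz representation,
\[ \lambda^{-1}-F^{-1}=\cC\sigma_F \]
for a finite positive measure $\sigma_F$ supported in $\supp g\cup Z(F)$. A
zero $c$ is an atom of $\sigma_F$ of weight $1/F'(c)$. The following lemma
halves all these atoms at once.

\begin{lemma}[Halving Lemma]\label{halving}
Let $F=\lambda+\cC g\in\cF$ and $\beta,r>0$. There is
$\tilde F=\tilde\lambda+\cC\tilde g\in\cF$ with the following properties.
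\begin{enumerate}
\item $\|\tilde F-F\|_h\le r$ and $\Im\tilde F\ge\Im F$.
\item $\supp\tilde g$ lies in the union of $\supp g$ and the
$r$-neighborhood of $Z(F)$.
\item $Z(\tilde F)$ consists of distinct points $c^\pm$, two for each
$c\in Z(F)$, and
\[ |c^\pm-c|\le r,\qquad
\Big|\frac{\tilde F'(c^\pm)}{F'(c)}-2\Big|\le\beta. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S(\zeta)=\zeta+\cC\kappa_\alpha(\zeta)$. We have $\Im S\ge\Im\zeta$, and
$\Im S>0$ on $(-\alpha,\alpha)$. On the rest of the real axis $S$ is real and
odd, and it increases on $[\alpha,\infty)$. As $\alpha\to0$, $S$ converges to
$\zeta-1/\zeta$ near $\pm1$, together with its derivative. We may therefore
fix $\alpha<1/2$ so that the only zeros of $S$ in $\Cb$ are $\pm\zeta_0$, where
$1/2<\zeta_0<2$ and $|S'(\pm\zeta_0)-2|\le\beta/2$.

For small $\ell>0$ put
\[ \tilde F=\ell\,S(F/\ell)=F+\ell\,(\cC\kappa_\alpha)(F/\ell). \]
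The last term has nonnegative imaginary part. It is bounded by $C\ell$ and has
Lipschitz constant at most $C$, with $C$ independent of $\ell$. Treating
$|z-z'|\le\sqrt\ell$ and $|z-z'|>\sqrt\ell$ separately, we get
\[ \|\tilde F-F\|_h\le C\big(\sqrt\ell+1/h(\ell^{-1/2})\big). \]
This gives (1) for small $\ell$.

The function $\tilde F$ is bounded, analytic in $\Cp$ and smooth up to the real
axis, and it has a positive limit at infinity. It is real at those real points
outside $\supp g$ where $|F|\ge\alpha\ell$. For small $\ell$, the set
$\{|F|\le2\ell\}$ lies in arbitrarily small discs about the zeros of $F$, on
which $F$ is univalent. Now (C2) gives $\tilde F=\tilde\lambda+\cC\tilde g$
with (2). The zeros of $\tilde F$ are the solutions of $F=\pm\zeta_0\ell$. Each
disc contains one solution $c^\pm$ for each sign. It is real and lies outside
$\supp\tilde g$, so $\tilde F\in\cF$. Finally,
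$\tilde F'(c^\pm)=S'(\pm\zeta_0)F'(c^\pm)$ and $c^\pm\to c$ as $\ell\to0$,
which gives (3).
\end{proof}

\section{The Cantor Construction}\label{cantor}

We now iterate Lemma~\ref{halving}. The scheme of halving point masses with
summable relative losses and passing to a weak limit was used by Kiselev
\cite{Kis} for Schr\"odinger operators with decaying potentials.

Start from $F_0$, and use $\beta=2^{-n-1}$ in the step from $F_n$ to $F_{n+1}$.
Whatever the values of $r$, the set $Z_n=Z(F_n)$ has $2^n$ points, and there is
a constant $B$ such that
\begin{equation}\label{deriv}
B^{-1}2^n<F_n'<B\,2^n\qquad\text{on }Z_n .
\end{equation}
Suppose that $F_n=\lambda_n+\cC g^{(n)}$ has been constructed. By Dirichlet's
approximation theorem there is $t_n\ge n$ with $|e^{it_nc}-1|<2^{-n}$ on $Z_n$.
Choose a compact neighborhood $U_n\subset\R$ of $Z_n$, disjoint from
$\supp g^{(n)}$ and contained in $U_{n-1}$ if $n\ge1$, so small that
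\begin{equation}\label{Un}
|U_n|\le2^{-n},\quad\text{and}\quad
|e^{it_nc}-1|\le2^{-n},\quad F_n'(c)\ge B^{-1}2^n\quad\text{for }c\in U_n .
\end{equation}
Let $d_n=\inf_{\R\setminus U_n}|F_n|>0$. We obtain $F_{n+1}$ from
Lemma~\ref{halving} with
\[ r\le2^{-n-2}\min(10^{-2},d_0,\dots,d_n), \]
taking $r$ so small that the closed $r$-neighborhood of $Z_n$ lies in the
interior of $U_n$. This completes the inductive step.

The sequence $F_n$ converges in $\|\cdot\|_h$ to a function $F_\infty$, and
\begin{equation}\label{close}
\|F_\infty-F_n\|_h\le\tfrac12\min(10^{-2},d_n).
\end{equation}
Put $\lambda=\lim\lambda_n$, $F=F_\infty/\lambda$ and $K=\bigcap_nU_n$.

\begin{proposition}\label{prop}
We have $F=1+\cC g$, where $g\ge0$ has compact support, $\|F\|_h<\infty$ and
$\Re F\ge-1/4$. The set $K$ has Lebesgue measure zero and contains all zeros
of $F$, and $e^{it_nc}\to1$ uniformly on $K$. The measure $\sigma$ defined by
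$1-1/F=\cC\sigma$ has no atoms, and $\sigma(K)>0$.
\end{proposition}

\begin{proof}
All $g^{(n)}$ are supported in $\supp g^{(0)}\cup U_0$ and converge uniformly.
The assertions about $F$ and $K$ now follow from \eqref{seed}, \eqref{Un} and
\eqref{close}.

The measures $\lambda\sigma_{F_m}$ have a common compact support, and their
Cauchy transforms converge to $1-1/F$ in $\Cp$. Hence they converge weakly to
$\sigma$. For $m\ge n$ we have $Z_m\subset U_n$, so \eqref{deriv} gives
$\sigma_{F_m}(U_n)\ge1/B$. As $U_n$ is closed, $\sigma(U_n)\ge\lambda/B$, and
therefore $\sigma(K)\ge\lambda/B$.

By (C3), an atom $c$ of $\sigma$ is a zero of $F$, so it lies in every $U_n$.
Since $\Im F_\infty\ge\Im F_n$,
\[ \sigma(\{c\})=\lim_{\eta\downarrow0}\frac\eta{|F(c+i\eta)|}
\le\lim_{\eta\downarrow0}\frac{\lambda\eta}{\Im F_n(c+i\eta)}
=\frac\lambda{F_n'(c)}\le\lambda B\,2^{-n}. \]
Thus there are no atoms.
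\end{proof}

\section{Singular Continuous Spectrum}\label{sc}

Let $b$ be admissible and convex. The operator
\[ H_k=b+\sqrt{b''}\,G_k\sqrt{b''} \]
is self-adjoint on $L^2(I)$, and $L_k\sqrt{b''}=\sqrt{b''}H_k$. The subspace
$L^2(\{b''=0\})$ reduces $H_k$. There $H_k$ is multiplication by $b$, which is
absolutely continuous. The substitution $\omega=\sqrt{b''}f$ identifies $\cH$
with the direct sum over $k\ne0$ of the operators $kH_k$ restricted to
$L^2(\{b''>0\})$. So it is enough to study the singular spectrum of $H_k$.

For $z\in\Cp$, let $w=(H_k-z)^{-1}f$ and $\phi=G_k(\sqrt{b''}w)$. Then
\begin{equation}\label{Hres}
w=\frac{f-\sqrt{b''}\phi}{b-z},\qquad
T_z\phi=j_z:=\frac{\sqrt{b''}f}{b-z}.
\end{equation}

\begin{lemma}\label{lap}
The singular part of the spectral measure of $H_k$ is carried by the set of
real zeros of $D_k$.
\end{lemma}

\begin{proof}
For real $f\in C_c^\infty(-1,1)$, \eqref{Hres} gives
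\[ \langle(H_k-z)^{-1}f,f\rangle
=\int\frac{f^2}{b-z}\,dy-\int j_z\,T_z^{-1}j_z\,dy . \]
The function $\sqrt{b''}f$ is H\"older continuous. By (C1) and
Lemma~\ref{limit}, the right side is bounded near every real point at which
$D_k\ne0$. The spectral measure of $f$ is therefore absolutely continuous near
such points, and these $f$ span a dense subspace.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Apply Lemma~\ref{realize} to the function $F$ of Proposition~\ref{prop}. By
property (3) the profile is convex. It satisfies \eqref{modulus}, because
$\|F\|_h<\infty$, $h$ is nondecreasing and $b'/\eps\ge1$. By Lemma~\ref{lap},
$H_k$ is absolutely continuous for $k\ge2$, and the singular spectral measure
of $H_1$ is carried by $\eps K$.

Let $e_\pm=\sqrt{b''}\sinh(1\mp y)$. For any $w\in L^2$ and
$\phi=G_1(\sqrt{b''}w)$, integration by parts gives
\begin{equation}\label{pair}
\langle w,e_\pm\rangle=\pm\phi'(\mp1)\sinh2 .
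\end{equation}
Take $f=e_-$ in \eqref{Hres}, so that $j_z=q_z\sinh(1+y)$. Then
\[ \int\phi_+j_z\,dy=\int(\phi_+''-\phi_+)\sinh(1+y)\,dy=\phi_-(1,z)-\sinh2 . \]
Together with \eqref{wall} and \eqref{pair}, this yields
\begin{equation}\label{matrix}
\frac{\langle(H_1-z)^{-1}e_-,e_+\rangle}{\sinh2}
=1-\frac1{D_1(z)}=\cC\sigma(z/\eps).
\end{equation}
So the spectral measure of the pair $e_-,e_+$ is a positive multiple of a
dilate of $\sigma$. In particular, the spectral projection of $H_1$ for the
null set $\eps K$ is nonzero.

Suppose that $H_1w=cw$ with $\|w\|=1$. Then $D_1(c)=0$ by Lemma~\ref{lap}, so
$g(c/\eps)=0$. Hence $b''$ vanishes where $b=c$, and $b''/(b-c)$ is integrable.
The function $\phi=G_1(\sqrt{b''}w)$ satisfies
\[ w=-\frac{\sqrt{b''}\phi}{b-c},\qquad
\phi''=\Big(1+\frac{b''}{b-c}\Big)\phi,\qquad \phi(\pm1)=0 . \]
By uniqueness for this differential equation, the eigenvalue is simple and
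$\phi'(\pm1)\ne0$. By \eqref{pair}, the spectral measure of $e_-,e_+$ has the
nonzero atom $\langle e_-,w\rangle\langle w,e_+\rangle$ at $c$. This
contradicts \eqref{matrix}, since $\sigma$ has no atoms. Thus $\cH$ has no
eigenvalues, and $P_{\rm sc}\ne0$.

Finally, let $T_n=t_n/\eps$. Since $e^{\pm iT_nc}\to1$ uniformly on $\eps K$,
the operators $e^{-iT_n\cH}$ tend to the identity on the singular continuous
subspace. On the absolutely continuous subspace they tend weakly to zero. So
$\omega(T_n)\to P_{\rm sc}\omega_0$ weakly in $\cX$. The map $\omega\mapsto u$
is compact from $\cX$ to $L^2$, and the last assertion follows.
\end{proof}

The proof of sharpness is of the same kind as the analysis of the borderline
case of the Friedrichs model (cf.\ \cite{PP}).

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Fix $k$. The function $a_k$ is $C^1$ and vanishes at $v_\pm$. So $g_k\ge0$ is
Lipschitz on $\R$, say with constant $M>0$. Let $Z$ be the set of real zeros of
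$D_k$. By Lemma~\ref{lap} it suffices to show that $Z$ is countable.

If $c_0\ne c_1$ belong to $Z$, then $g_k$ vanishes at both points. Subtracting
the equations $D_k(c_j)=0$, we get
\[ \int\frac{g_k(c)\,dc}{(c-c_0)(c-c_1)}=0 . \]
The integrand is negative only between $c_0$ and $c_1$, where its modulus is at
most $2M/|c_1-c_0|$. So the integral over the rest of the line is at most $2M$.
If $c_0$ is not isolated in $Z$, Fatou's lemma gives
$\int g_k(c)(c-c_0)^{-2}dc\le2M$. Therefore
\[ |D_k(c_0+i\eta)|
=\eta\,\Big|\int\frac{g_k(c)\,dc}{(c-c_0)(c-c_0-i\eta)}\Big|\le2M\eta . \]
Now $1-1/D_k$ is the Cauchy transform of a finite positive measure. By (C3)
this measure has an atom of weight at least $1/(2M)$ at $c_0$. Hence all but
finitely many points of $Z$ are isolated, and $Z$ is countable.
\end{proof}

\section{Growth Without Unstable Modes}\label{grow}

A singular inner function becomes smooth up to the boundary when it is
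multiplied by a sufficiently flat outer function. This is a familiar device in
function theory (see \cite{Carl,TW}), and Lemma~\ref{realize} lets us apply it
to $D_1$.

\begin{proof}[Proof of Theorem~\ref{growth}(a)]
1. We first choose the profile. With the principal branch, let
\[ \Psi_0(z)=-(-iz)^{-1}-(-iz)^{-2/3}. \]
Then $\Re\Psi_0\le-\frac12|z|^{-2/3}$ on $\Cb\setminus\{0\}$. Take a real
$\chi\in C_c^\infty(\R)$ equal to $1$ near the origin, and put
\[ w=\pi^{-1}(1-\chi)\Im\Psi_0|_\R,\qquad \Psi=\Psi_0-\cC w . \]
The function $w$ and all its derivatives are in $L^2$. Writing $\cC w$ as a
Fourier integral, we see that it is bounded and smooth on $\Cb$ and tends to
zero at infinity. On $\R\setminus\{0\}$ we have $\Im\Psi=\chi\Im\Psi_0$.

For $\delta>0$ let $F=F_0e^{\delta\Psi}$. This function is bounded and analytic
in $\Cp$, tends to $1$ at infinity and has no zeros in $\Cb\setminus\{0\}$. Its
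boundary values are real outside a compact set. They are also smooth, because
the derivatives of $\Psi$ grow only polynomially at the origin. By (C2),
$F=1+\cC g$ with $g\in C_c^\infty$ real.

Since $F_0(0)=0$, $\Re\Psi$ is bounded above, and $\Psi$ is bounded away from
the origin, we have $F\to F_0$ uniformly as $\delta\to0$. By \eqref{seed} we can
fix $\delta$ so that $\Re F\ge-1/4$. Lemma~\ref{realize} then gives a smooth,
spectrally stable profile with $b'>0$ and $D_1(z)=F(z/\eps)$. We take $\eps$ so
small that $b''$ is supported in $[-1/2,1/2]$.

2. Let $\omega_0=f(y)\cos x$, where $0\le f\in C_c^\infty(1/2,1)$ and
$f\not\equiv0$. The function $e^{-itL_1}f$ vanishes on $[-1,-1/2]$, so on this
interval
\[ G_1e^{-itL_1}f=A(t)\sinh(1+y). \]
Hence $\|u(t)\|_{L^2}\ge c_1|A(t)|$ with $c_1>0$. The spectrum of the bounded
operator $L_1$ is real, so the Laplace transform $\hat A(s)$ exists for
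$\Re s>0$. On the support of $f$ we have $\phi_+=\sinh(1-y)$, and \eqref{res},
\eqref{wall} give
\[ \hat A(s)=-i\,\frac{N(is)}{D_1(is)},\qquad
N(z)=\frac1{\sinh2}\int\frac{f(y)\sinh(1-y)}{b(y)-z}\,dy . \]
The function $N$ is bounded in $\Cp$ and analytic near $0$, with $N(0)>0$. So
$\hat A$ is bounded in the right half-plane away from $s=0$, and
$\hat A(s)=A(0)/s+O(|s|^{-2})$ at infinity. Near $s=0$,
\[ \hat A(s)=\frac{R(s)}s\,e^{\Lambda(s)},\qquad
\Lambda(s)=\mu s^{-1}+\mu's^{-2/3}, \]
where $\mu=\delta\eps$ and $\mu'=\delta\eps^{2/3}$. By \eqref{seed}, $R$ is
continuous at $0$ and $R(0)\ne0$.

3. For large $t$ define $\eta$ by $t=-\Lambda'(\eta)$, so that
$\eta\sim\sqrt{\mu/t}$. Invert the Laplace transform of $A(t)-A(0)e^{-t}$ along
the line $s=\eta+i\tau$. For a small fixed $r$ we obtain
\[ A(t)=\frac1{2\pi}\int_{-r}^r\frac{R(s)}s\,e^{st+\Lambda(s)}\,d\tau
+O(e^{\eta t}). \]
On this line
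\[ \Re\Lambda(s)-\Lambda(\eta)\le-\frac{\mu\tau^2}{\eta(\eta^2+\tau^2)} . \]
Thus the range $\eta\le|\tau|\le r$ contributes
$O(\eta^{-1}e^{-\mu/(2\eta)})\,e^{\eta t+\Lambda(\eta)}$. For $|\tau|\le\eta$ put
$\tau=\eta^{3/2}\xi$. By Taylor's formula,
$i\tau t+\Lambda(s)-\Lambda(\eta)\to-\mu\xi^2$ for each $\xi$ as $t\to\infty$,
and the real part of this expression is at most $-\mu\xi^2/2$. Dominated
convergence gives
\[ A(t)=\big(R(0)+o(1)\big)\sqrt{\frac\eta{4\pi\mu}}\;e^{\eta t+\Lambda(\eta)}. \]
Since $\eta t+\Lambda(\eta)\ge2\sqrt{\mu t}$, the assertion holds with any
$c<2\sqrt\mu$.
\end{proof}

The upper bound comes from a general fact about operators with trace class
imaginary part. Its proof uses the characteristic function and its determinant
in the standard way (see \cite{GK,Nab}). We give the details because we need
constants that are uniform in $k$.

\begin{lemma}\label{abstract}
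Let $L$ be a bounded operator on a Hilbert space with no eigenvalues in $\Cp$.
Suppose that $V=(L-L^*)/2i$ is of trace class, and let $m=2\tr V_+$, where
$V_+$ is the positive part of $V$. Then
$\|e^{-itL}\|\le\sqrt2\,e^{2\sqrt{mt}}$ for $t\ge0$.
\end{lemma}

\begin{proof}
As a compact perturbation of a self-adjoint operator, $L$ has no spectrum in
$\Cp$. Put $W=(2V_+)^{1/2}$ and $L_0=L-iW^2$, so that
\begin{equation}\label{diss}
\Im\langle L_0w,w\rangle\le-\tfrac12\|Ww\|^2 .
\end{equation}
Differentiating $\|e^{-itL_0}f\|^2$, we get
\begin{equation}\label{smooth}
\int_0^\infty\|We^{-itL_0}f\|^2dt\le\|f\|^2 .
\end{equation}
For $z\in\Cp$ let $\Theta(z)=1+iW(L_0-z)^{-1}W$. Then
\begin{equation}\label{inter}
\Theta(z)\,W(L-z)^{-1}=W(L_0-z)^{-1}.
\end{equation}
If $w=(L_0-z)^{-1}W\xi$, then by \eqref{diss}
\[ \|\Theta\xi\|^2=\|\xi\|^2+2\Im\langle(L_0-z)w,w\rangle+\|Ww\|^2\le\|\xi\|^2 . \]
Also, $\Theta\xi=0$ implies $(L-z)w=0$, hence $w=0$ and $\xi=0$. So $\Theta$ is
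an invertible contraction, and $\Theta-1$ is of trace class.

It follows that $U=-\log|\det\Theta|$ is a nonnegative harmonic function in
$\Cp$. Since $\eta(\Theta(i\eta)-1)\to-W^2$ in trace norm, we have
$\eta U(i\eta)\to m$ as $\eta\to\infty$. By the Herglotz representation,
$U=\Im\cC\nu$ for a positive measure $\nu$ of mass $m$, and so
$U(z)\le m/\Im z$. All eigenvalues of $\Theta^*\Theta$ lie in $(0,1]$ and their
product is $|\det\Theta|^2$. Hence
\[ \|\Theta(z)^{-1}\|\le e^{m/\Im z}. \]
Plancherel's theorem on the line $\Im z=\eta$, with \eqref{inter} and
\eqref{smooth}, now gives
\[ \int_0^\infty e^{-2\eta s}\|We^{-isL}f\|^2ds\le e^{2m/\eta}\|f\|^2 . \]
Since $\frac d{ds}\|e^{-isL}f\|^2\le\|We^{-isL}f\|^2$, we conclude that
$\|e^{-itL}\|^2\le1+e^{2\eta t+2m/\eta}$. It remains to take the infimum over
$\eta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}(b)]
Apply Lemma~\ref{abstract} to $L=kL_k$, $k\ne0$. The operator
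$V=k(b''G_k-G_kb'')/2i$ has trace zero. Therefore $m$ equals its trace norm,
and
\[ m\le|k|\,\|b''\|_\infty\tr G_k
=\|b''\|_\infty\sum_{n\ge1}\frac{|k|}{k^2+\pi^2n^2/4}\le\|b''\|_\infty . \]
This bound does not depend on $k$, and the theorem follows from Parseval's
identity.
\end{proof}

\section{Discussion}\label{disc}

Our examples are consistent with the damping theorems quoted in the
introduction. By Lemma~\ref{limit}, every real zero of $D_1$ gives a neutral
solution of the Rayleigh equation in $H^1_0$. The flow of
Theorem~\ref{main}(a) has uncountably many such solutions. None of them has
vorticity in $\cX$, and they play the role of generalized eigenfunctions for
the singular continuous spectrum. The flow of Theorem~\ref{growth}(a) has a
single neutral wave speed, at which $D_1$ vanishes to infinite order.

We have not tried to find the best constant in the exponent of
Theorem~\ref{growth}(b). In our example the curvature of the profile is
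confined to a thin layer, and the constant $c$ is small. A sharp value would
presumably require a version of Lemma~\ref{realize} without a small parameter.

All our results concern the linearized equation. The usual passage from linear
to nonlinear instability relies on a dominant exponential rate, and it does not
apply directly to growth like $e^{c\sqrt t}$. We do not know whether the flow of
Theorem~\ref{growth}(a) is nonlinearly unstable, nor whether the recurrence in
Theorem~\ref{main}(a) has a counterpart for the full Euler equation.

\end{document}
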